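\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Af}{\mathbb{A}_{\mathrm{f}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
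\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Multiplicities of Hecke eigenvalues in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a power-saving bound, in the weight aspect, for the multiplicities of Hecke eigenvalues on any adjoint group over $\QQ$ whose real points have discrete series. The bound is uniform in the eigenvalue, and applies to all polynomial relations of bounded degree among finitely many Hecke eigenvalues. For Siegel cusp forms of degree $g$ and weight $k$, whose dimension has order $k^{g(g+1)/2}$, it gives $O(k^{g(g+1)/2-1})$. We obtain the same saving for the number of forms with any prescribed local component that is not square-integrable.
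\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

This article is concerned with the following question: among the eigenforms of a fixed level and a large weight, how many can have the same Hecke eigenvalue at a given prime? For elliptic modular forms of weight $k$, the equidistribution theorem of Serre \cite{Ser97} and Conrey--Duke--Farmer \cite{CDF97} shows that the proportion tends to zero. Murty--Sinha \cite{MS09} bounded it by $O(1/\log k)$; see \cite{KMRX26} for recent refinements. The equidistribution theorem has been extended to groups with discrete series by Shin \cite{Shi12} and Shin--Templier \cite{ST16}, and to holomorphic Siegel forms of degree two by Kim--Wakatsuki--Yamauchi \cite{KWY20}.

These works use the trace formula, which bounds a multiplicity by counting all the eigenvalues in a small neighbourhood. As Calegari--Sardari explain in \cite[\S 1.1]{CS21}, the saving obtained in this way is only logarithmic, just as it is for Laplace eigenvalues. Sardari \cite{Sar18} and Calegari--Sardari overcame this barrier for the eigenvalue $0$ on elliptic modular forms, using the special shape of the associated local Galois representation. For an arbitrary eigenvalue on a group of higher rank, we know of no power saving in the literature.

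In this paper we save a full power of the weight, for all eigenvalues simultaneously and for all adjoint groups with discrete series. The proof uses neither Galois representations nor the classification of automorphic representations, so it includes the exceptional groups.

\subsection{Overview of results}

We begin with Siegel modular forms. Fix $g\ge2$, a level $N$, and an irreducible algebraic representation $\xi$ of $\GL_g$, for instance the trivial one. Let $S_k$ be the space of cusp forms of degree $g$ and weight $\xi\otimes\det^k$ on $\Gamma_0(N)$. For large $k$ of the appropriate parity, $\dim S_k$ has order of magnitude $k^d$, where $d=g(g+1)/2$. At a prime $\ell\nmid N$ we have the $g$ standard Hecke operators $T(\ell),T_1(\ell^2),\dots,T_{g-1}(\ell^2)$.

\begin{lettertheorem}[Theorem \ref{thm:siegel}]
Fix a finite set $\Sigma$ of primes not dividing $N$, and an integer $n\ge1$. There is a constant $C$ such that, for every $k\ge1$ and every non-zero complex polynomial $Q$ of degree at most $n$ in the standard Hecke operators at $\Sigma$,
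\[ \dim\ker(Q\mid S_k)\le Ck^{d-1}. \]
In particular, every eigenvalue of $T(\ell)$ on $S_k$ has multiplicity $O(k^{d-1})$, with an implied constant independent of the eigenvalue.
\end{lettertheorem}

Now let $G$ be an adjoint semisimple group over $\QQ$ such that $G(\RR)$ has discrete series, and fix a level $K$. For a dominant weight $\lambda$, let $V_\lambda$ be the algebraic representation of highest weight $\lambda$, and $\cS_\lambda$ the cuspidal cohomology of level $K$ with coefficients in $V_\lambda$. We call $\lambda$ \emph{faithful} if $V_\lambda$ is faithful, and write $m(\lambda)$ for the smallest \emph{non-zero} coordinate of $\lambda$ in the basis of fundamental weights. We call a Hecke operator \emph{non-degenerate} if it is injective on $L^2(G(\Af)/K)$. This holds for every non-zero element of the spherical Hecke algebra.

\begin{lettertheorem}[Theorem \ref{thm:main}]
Fix a finite-dimensional space $\cW$ of Hecke operators of level $K$, and a dominant weight $\mu$. There is a constant $C$ such that
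\[ \dim\ker(T\mid\cS_{\lambda+\mu})\le C\,\frac{\dim V_\lambda}{m(\lambda)} \]
for all non-degenerate $T\in\cW$ and all faithful dominant weights $\lambda$.
\end{lettertheorem}

The trivial bound is $O(\dim V_\lambda)$. The exponent of $m(\lambda)$ is optimal in this generality (Remark \ref{rem:sharp}). Since ramified Hecke operators are allowed, we can also treat arbitrary local components.

\begin{lettertheorem}[Theorem \ref{thm:local}]
Fix a prime $\ell$ and a dominant weight $\mu$. There is a constant $C$ such that, for every faithful $\lambda$ and every irreducible smooth representation $\sigma$ of $G(\QQ_\ell)$ that is not square-integrable, the cuspidal representations $\pi$ with $\pi_\ell\cong\sigma$ contribute at most $C\dim V_\lambda/m(\lambda)$ to the dimension of $\cS_{\lambda+\mu}$.
\end{lettertheorem}

The proofs rest on $p$-adic interpolation at an auxiliary prime. The cohomology in every weight is obtained by specializing one complex over a non-commutative Iwasawa algebra. We show that the dimension of the kernel of $T$ on interior cohomology is therefore an integer multiple of $\dim V_\lambda$, up to an error $O(\dim V_\lambda/m(\lambda))$ which is uniform in $T$. The qualitative equidistribution theorem then forces this integer to vanish.

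The strategy of converting a limit multiplicity theorem into a power saving by means of Iwasawa algebras is due to Calegari--Emerton \cite{CE09}, who applied it to the archimedean component in the level aspect. It was carried over to the weight aspect for $\GL_2$ by Marshall \cite{Mar12}, Hu \cite{Hu21} and Fu \cite{Fu24}. The closest precedent for our algebraic results is \cite[Theorem 1.4]{Fu24}, which treats a fixed module over the Iwasawa algebra of an open subgroup of $\SL_2(\Zp)^r$; extensions to other groups are discussed in \cite{GS24}. Our applications need arbitrary groups, weights on the walls of the dominant cone, and above all estimates that are uniform as the module varies with the eigenvalue. We prove these estimates directly.

\section{Background on cohomological automorphic forms}

\subsection{Notation}

Let $G$ be a connected adjoint semisimple group over $\QQ$, and suppose that $G(\RR)$ has a compact maximal torus. Let $\fg$ be the complexified Lie algebra of $G(\RR)$, let $K_\infty$ be a maximal compact subgroup, and put $X=G(\RR)/K_\infty$.

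Fix a maximal torus and a Borel subgroup of $G_\CC$, and let $\rho$ be half the sum of the positive roots. The \emph{coordinates} of a dominant weight $\lambda$ are the integers $\langle\lambda,\alpha^\vee\rangle$ for $\alpha$ simple. Its \emph{support} is the set of $\alpha$ for which this integer is non-zero. Thus $\lambda$ is faithful if and only if its support meets every simple factor of $G_\CC$. For such $\lambda$ we put
\[ e(\lambda)=\frac{\dim V_\lambda}{m(\lambda)}, \]
where $m(\lambda)$ is the smallest non-zero coordinate. We call $\lambda$ \emph{regular} if no coordinate vanishes.

For an open compact subgroup $K\subset G(\Af)$, let $\cH(K)$ be the convolution algebra of compactly supported bi-$K$-invariant complex functions, for the Haar measure giving $K$ volume $1$. It has the involution $T^*(g)=\overline{T(g^{-1})}$. We use similar notation for local factors of $K$.

\subsection{Cohomology and Hecke actions}

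Consider the finite-dimensional $\cH(K)$-module
\[ \cA_\lambda=\bigoplus_\pi\Big(H^*(\fg,K_\infty;\pi_\infty\otimes V_\lambda)\otimes\pi_{\mathrm f}^K\Big)^{\oplus m_{\mathrm{disc}}(\pi)}, \]
where $\pi$ runs over the discrete automorphic spectrum of $G$. We define $\cS_\lambda$ in the same way using the cuspidal spectrum. Since each $\pi$ is unitary, $\cA_\lambda$ has an inner product for which $T^*$ is adjoint to $T$.

Let $Y_K=G(\QQ)\backslash(X\times G(\Af))/K$. We write $H^*_!$ for the image of compactly supported cohomology in ordinary cohomology. The following comparison is standard; see \cite{Bor81} for the first assertion and \cite{BC83} for the second.

\begin{theorem}[Borel, Borel--Casselman]\label{thm:borel}
Suppose that the groups $G(\QQ)\cap gKg^{-1}$, for $g\in G(\Af)$, are torsion-free. Then $\cS_\lambda$ is an $\cH(K)$-submodule of $H^*_!(Y_K,V_\lambda)$, and $H^*_!(Y_K,V_\lambda)$ is a subquotient of $\cA_\lambda$.
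\end{theorem}

For an operator on a finite-dimensional space, the kernel and cokernel have the same dimension. Hence this dimension cannot increase on passing to a stable subquotient. We shall use this without further comment.

\subsection{Non-degenerate operators}

\begin{definition}
An element $T\in\cH(K)$ is \emph{non-degenerate} if it acts injectively on $L^2(G(\Af)/K)$, the space of $K$-fixed vectors in the right regular representation.
\end{definition}

If $K=K^\Sigma K_\Sigma$ for a set of primes $\Sigma$, then $L^2(G(\Af)/K)$ is a Hilbert sum of copies of the analogous $\cH(K_\Sigma)$-module. So the non-degeneracy of $T\in\cH(K_\Sigma)$ can be tested at $\Sigma$, and does not depend on $K^\Sigma$.

\begin{lemma}\label{lem:spherical}
Suppose that $\Sigma$ is finite and $K=K^\Sigma\prod_{\ell\in\Sigma}K_\ell$ with each $K_\ell$ hyperspecial. Then every non-zero $T\in\bigotimes_{\ell\in\Sigma}\cH(K_\ell)$ is non-degenerate.
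\end{lemma}

\begin{proof}
The Satake transform of $T$ is a non-zero Laurent polynomial, so it is non-zero almost everywhere on the compact torus of unitary unramified characters. By \cite{Mac71}, the spherical Plancherel measure comes from an absolutely continuous measure on this torus.
\end{proof}

\begin{lemma}\label{lem:local}
Suppose that $K=K^\ell K_\ell$. There is a finite-dimensional subspace $\cW\subset\cH(K_\ell)$ with the following property. For every irreducible smooth representation $\sigma$ of $G(\QQ_\ell)$ that is not square-integrable, some non-degenerate $T\in\cW$ annihilates $\sigma^{K_\ell}$.
\end{lemma}

\begin{proof}
By \cite{Ber84}, the algebra $\cH(K_\ell)$ is finitely generated and its simple modules have bounded dimension. We also use Harish-Chandra's Plancherel theorem \cite{Wal03}. It expresses the $\cH(K_\ell)$-module $L^2(G(\QQ_\ell)/K_\ell)$ as a direct integral of multiples of the modules $I_j(\chi)^{K_\ell}$, for finitely many families
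\[ I_j(\chi)=\Ind_{P_j}^{G(\QQ_\ell)}(\delta_j\otimes\chi),\qquad 1\le j\le r. \]
Here $\delta_j$ is a discrete series representation of a Levi factor of the parabolic subgroup $P_j$, and $\chi$ runs over the compact torus of unitary unramified characters of this Levi factor. The measure on this torus is absolutely continuous, and $I_j(\chi)$ is irreducible for almost all $\chi$.

If $P_j=G(\QQ_\ell)$, the family consists of one square-integrable representation. Otherwise the torus has positive dimension, and a given isomorphism class occurs for only finitely many $\chi$. In either case the family has an irreducible member $\tau_j\not\cong\sigma$.

By the Jacobson density theorem, the image of $\cH(K_\ell)$ in $\End(\sigma^{K_\ell})\times\prod_j\End(\tau_j^{K_\ell})$ contains $(0,1,\dots,1)$. The dimension of this image is at most some integer $n$ independent of $\sigma$. It is therefore spanned by the words of length at most $n$ in a fixed finite set of generators. Let $\cW$ be the span of these words, and let $T\in\cW$ map to $(0,1,\dots,1)$. For each $j$, the function $\chi\mapsto\det(T\mid I_j(\chi)^{K_\ell})$ is a Laurent polynomial taking the value $1$. It is thus non-zero almost everywhere, and $T$ is non-degenerate.
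\end{proof}

\subsection{Limit multiplicities}

For regular $\lambda$, the space $\cA_\lambda$ is concentrated in the middle degree \cite{VZ84}. The trace of a Hecke operator on it is then, up to a fixed sign, the $L^2$-Lefschetz number computed by Arthur \cite{Art89}. The following consequence of Arthur's formula is the weight aspect of the Plancherel density theorem \cite{Shi12}, \cite[\S 9]{ST16}, for test functions in the Hecke algebra. It uses our assumption that $G$ has trivial centre.

\begin{theorem}[Shin]\label{thm:shin}
There is a constant $c_K$ such that for each $T\in\cH(K)$,
\[ \frac{\operatorname{tr}(T\mid\cA_\lambda)}{\dim V_\lambda}\longrightarrow c_K\,T(1) \]
as all the coordinates of $\lambda$ tend to infinity.
\end{theorem}

\begin{corollary}\label{cor:littleo}
If $T$ is non-degenerate, then $\dim\ker(T\mid\cA_\lambda)=o(\dim V_\lambda)$ as all the coordinates of $\lambda$ tend to infinity.
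\end{corollary}

\begin{proof}
Put $B=T^*T$. Let $\eta_\lambda$ be the counting measure of the eigenvalues of $B$ on $\cA_\lambda$, divided by $\dim V_\lambda$. Let $\eta$ be the spectral measure of $B$ on $L^2(G(\Af)/K)$ at the vector $\mathbf 1_K$. All these measures are supported in $[0,\|B\|_{L^1}]$, and the $n$-th moment of $\eta$ is $B^n(1)$. Theorem \ref{thm:shin} therefore shows that $\eta_\lambda\to c_K\eta$ weakly. As $\{0\}$ is closed, $\limsup\eta_\lambda(\{0\})\le c_K\eta(\{0\})$. The right-hand side vanishes because $T$, and hence $B$, is injective on $L^2(G(\Af)/K)$.
\end{proof}

\section{Matrices over Iwasawa algebras}\label{sect:iwasawa}

\subsection{The corank estimate}\label{sect:setup}

Let $p$ be a prime and $\cG$ a split adjoint semisimple group scheme over $\Zp$. Fix $n\ge3$, and put
\[ K_p=\ker\big(\cG(\Zp)\to\cG(\ZZ/p^n)\big),\qquad \Lambda=\Zp[[K_p]]. \]
The group $K_p$ is torsion-free, and $\Lambda$ is left and right Noetherian \cite{Laz65}. In this section and in \S\ref{sect:corank}, the representations $V_\lambda$ have coefficients in $\Qpbar$. They are left modules over $\overline\Lambda=\Lambda\otimes_{\Zp}\Qpbar$. For a $\Qp$-subspace $W\subset\Lambda[1/p]$, we write $\overline W=W\otimes_{\Qp}\Qpbar$.

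\begin{theorem}[Corank estimate]\label{thm:corank}
Let $W\subset\Lambda[1/p]$ be finite-dimensional. There is a constant $C$ such that
\[ \dim\ker(f\mid V_\lambda)\le C\,e(\lambda) \]
for all non-zero $f\in\overline W$ and all faithful dominant weights $\lambda$.
\end{theorem}

The proof is a piece of $p$-adic analysis, independent of the rest of the paper, and we give it in \S\ref{sect:corank}. Here we deduce a version for matrices. Note first that $\overline\Lambda$ is a domain. Indeed, if $f$ and $g$ are non-zero and $m(\lambda)$ is large, the theorem shows that $fg$ acts non-trivially on $V_\lambda$.

\subsection{A uniform Ore condition}

\begin{lemma}\label{lem:ore}
For each finite-dimensional $W\subset\Lambda[1/p]$ there is a finite-dimensional $W'\subset\Lambda[1/p]$ with the following property. For all $f,g\in\overline W$ with $f\ne0$, there exist $u,v\in\overline{W'}$ with $uf=vg$ and $v\ne0$.
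\end{lemma}

\begin{proof}
We may assume $W\neq0$. Let $w_1,\dots,w_r$ be a basis, and put $\mathbf f=\sum x_iw_i$ and $\mathbf g=\sum y_iw_i$, where the $x_i$ and $y_i$ are central indeterminates. The polynomial ring $\Lambda[1/p][x,y]$ is a Noetherian domain, so it satisfies the Ore condition. It thus contains non-zero elements $\mathbf u,\mathbf v$ with $\mathbf u\mathbf f=\mathbf v\mathbf g$. Let $W'$ be the span of their coefficients.

The formula $(u,v)\mapsto u\mathbf f-v\mathbf g$ defines a family of linear maps from $W'\oplus W'$ to the finite-dimensional space $W'W$, given by a matrix over $\Qp[x,y]$. This matrix has a non-zero kernel over $\Qp(x,y)$. Its minors of size $2\dim W'$ therefore vanish identically, and every specialization has a non-zero kernel. So for all $f,g\in\overline W$ we can solve $uf=vg$ with $u,v\in\overline{W'}$ not both zero. If $f\ne0$ then $v\ne0$, since $\overline\Lambda$ is a domain.
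\end{proof}

\subsection{Ranks of specializations}

For an $a\times b$ matrix $A$ over $\overline\Lambda$, let $\rk_\lambda A$ be the rank of the induced linear map $V_\lambda^b\to V_\lambda^a$.

\begin{theorem}\label{thm:rank}
Fix integers $a,b\ge0$ and a finite-dimensional $W\subset\Lambda[1/p]$. There is a constant $C$ with the following property. For every $a\times b$ matrix $A$ with entries in $\overline W$, there is an integer $r(A)$ such that
\[ \big|\rk_\lambda A-r(A)\dim V_\lambda\big|\le C\,e(\lambda) \]
for all faithful dominant weights $\lambda$.
\end{theorem}

\begin{proof}
We use induction on $a$, for all $b$ and $W$ at once. If $A$ is zero or empty we take $r(A)=0$. Otherwise, permute the rows and columns so that $f=A_{11}$ is non-zero. For $i>1$, Lemma \ref{lem:ore} gives $u_i,v_i\in\overline{W'}$ with $u_if=v_iA_{i1}$ and $v_i\ne0$. Replace the $i$-th row by $v_i$ times itself minus $u_i$ times the first row. The result is
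\[ EA=\begin{pmatrix}f&*\\0&A'\end{pmatrix}, \]
where $E$ is lower triangular with diagonal $(1,v_2,\dots,v_a)$, and $A'$ has entries in $\overline{W'W}$. We have
\[ 0\le\rk_\lambda A-\rk_\lambda(EA)\le\sum_{i>1}\dim\ker(v_i\mid V_\lambda) \]
and
\[ 0\le\dim V_\lambda+\rk_\lambda A'-\rk_\lambda(EA)\le\dim\ker(f\mid V_\lambda). \]
By Theorem \ref{thm:corank}, both right-hand sides are $O(e(\lambda))$, with constants depending only on $a$ and $W$. The inductive hypothesis for $W'W$ gives the result, with $r(A)=1+r(A')$.
\end{proof}

\section{Control theorems}\label{sect:control}

We return to the group $G$ over $\QQ$. Fix a level $K$ and a finite-dimensional subspace $\cW\subset\cH(K)$.

\subsection{The auxiliary prime}\label{sect:prime}

For all but finitely many $p$ we have $K=K^pK_p$ and $\cW\subset\cH(K^p)$. By the Chebotarev density theorem, we can choose such a $p$ for which $G$ is split over $\Qp$. Let $\cG$ be a split model over $\Zp$, and fix an isomorphism $\CC\cong\Qpbar$.

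Shrinking $K_p$ enlarges the $\cH(K^p)$-module $\cS_\lambda$ and does not affect non-degeneracy. For the purpose of proving upper bounds, we may therefore assume that $K_p$ is a congruence subgroup as in \S\ref{sect:setup}. We do so throughout this section. The hypothesis of Theorem \ref{thm:borel} then holds, since $K_p$ is torsion-free.

\subsection{Complexes independent of the weight}

The following construction is familiar from the theory of completed cohomology; compare \cite{Eme06} and \cite[\S 6]{KT17}.

\begin{proposition}\label{prop:complex}
There exist finite matrices $d_c^q$, $d^q$ and $\iota^q$ over $\ZZ[K_p]$, and a matrix $t^q$ over $\ZZ[K_p]$ for each double coset $t\in K^p\backslash G(\Af^p)/K^p$, with the following properties for every algebraic representation $V$ of $G$ over $\Qpbar$.
\begin{itemize}
\item Acting on direct sums of copies of $V$, the matrices $d_c^q$ and $d^q$ define bounded complexes that compute $H^*_c(Y_K,V)$ and $H^*(Y_K,V)$.
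\item The matrices $\iota^q$ define a map of complexes inducing the natural map $H^*_c\to H^*$.
\item The matrices $t^q$ define an endomorphism of the second complex inducing the Hecke operator $t$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\overline X$ be the Borel--Serre partial compactification of $X$ \cite{BS73}. Give $G(\Af)$ the discrete topology, and put
\[ \cX=G(\QQ)\backslash(\overline X\times G(\Af))/K^p. \]
The abstract group $K_p$ acts freely on $\cX$, making it a covering space of the Borel--Serre compactification $\overline Y_K$. The local system attached to $V$ is the one associated with this covering and the action of $K_p\subset G(\Qp)$ on $V$. This identification respects the Hecke operators away from $p$. Hence $H^*(Y_K,V)$ and $H_c^*(Y_K,V)$ are computed by the $K_p$-equivariant $V$-valued singular cochains on $\cX$ and on the pair $(\cX,\partial\cX)$.

A double coset $t$ defines a correspondence on $\cX$ whose two legs are $K_p$-equivariant finite coverings. It therefore acts $\ZZ[K_p]$-linearly on singular chains. Lift a finite triangulation of $(\overline Y_K,\partial\overline Y_K)$ to $\cX$. The resulting absolute and relative simplicial chain complexes are bounded complexes of finite free $\ZZ[K_p]$-modules, and they are homotopy equivalent over $\ZZ[K_p]$ to the singular ones. Transporting the maps along these equivalences and choosing bases gives the required matrices. None of these choices involves $V$.
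\end{proof}

\subsection{Kernels of Hecke operators}

\begin{theorem}[Uniform control theorem]\label{thm:control}
Fix a dominant weight $\mu$. There is a constant $C$ with the following property. For every $T\in\cW$ there is an integer $\kappa(T)$ such that
\[ \Big|\dim\ker\big(T\mid H^*_!(Y_K,V_\lambda\otimes V_\mu)\big)-\kappa(T)\dim V_\lambda\Big|\le C\,e(\lambda) \]
for all faithful dominant weights $\lambda$.
\end{theorem}

\begin{proof}
Take $V=V_\lambda\otimes V_\mu$ in Proposition \ref{prop:complex}, and define $T^q$ from the matrices $t^q$ by linearity. If $\varphi$ is any map from the first complex to the second, then
\begin{equation}\label{eq:cone}
\rk H^q(\varphi)=\rk\begin{pmatrix}d_c^q&0\\ \varphi^q&d^{q-1}\end{pmatrix}-\rk d_c^q-\rk d^{q-1}.
\end{equation}
To see this, project the image of the block matrix to its first coordinate. The image of this projection is $\operatorname{im}d_c^q$, and its kernel is $\varphi^q(\ker d_c^q)+\operatorname{im}d^{q-1}$.

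The kernel of $T$ on $H^q_!$ has dimension $\rk H^q(\iota)-\rk H^q(T\iota)$. By \eqref{eq:cone}, this equals
\[ \rk\begin{pmatrix}d_c^q&0\\ \iota^q&d^{q-1}\end{pmatrix}-\rk\begin{pmatrix}d_c^q&0\\ T^q\iota^q&d^{q-1}\end{pmatrix}. \]
Fix a $\Qp$-rational basis of $V_\mu$, and let $(h_{ij})$ be the matrix of $h\in K_p$ in this basis. Then $h$ acts on $V\cong V_\lambda^{\dim V_\mu}$ through the matrix $(h_{ij}\cdot h)$ over $\Qp[K_p]$. So each of the two ranks has the form $\rk_\lambda A$, for a matrix $A$ over $\overline\Lambda$ that does not depend on $\lambda$.

The sizes of these matrices do not depend on $T$. Since $\cW$ involves only finitely many double cosets, their entries lie in $\overline W$ for a finite-dimensional space $W$ that does not depend on $T$ either. We conclude by applying Theorem \ref{thm:rank} and summing over $q$.
\end{proof}

\section{Bounds for multiplicities}

\subsection{The general bound}

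\begin{theorem}[Theorem B]\label{thm:main}
Let $K$ be any level, $\cW\subset\cH(K)$ a finite-dimensional subspace, and $\mu$ a dominant weight. There is a constant $C$ such that $\dim\ker(T\mid\cS_{\lambda+\mu})\le C\,e(\lambda)$ for all non-degenerate $T\in\cW$ and all faithful dominant weights $\lambda$.
\end{theorem}

\begin{proof}
We may assume that $K$ is as in \S\ref{sect:prime}. Let $T\in\cW$ be non-degenerate. We claim that $\kappa(T)=0$.

Since $\kappa(T)$ is independent of $\lambda$, we can compute it along the weights $\lambda=2j\rho$ with $j\to\infty$. The representation $V_{2j\rho}\otimes V_\mu$ is a sum of at most $\dim V_\mu$ irreducible representations $V_{2j\rho+\mu'}$, with $\mu'$ a weight of $V_\mu$. All the coordinates of $2j\rho+\mu'$ tend to infinity. Theorem \ref{thm:borel} and Corollary \ref{cor:littleo} therefore give
\[ \dim\ker\big(T\mid H^*_!(Y_K,V_{2j\rho}\otimes V_\mu)\big)=o(\dim V_{2j\rho}). \]
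As $m(2j\rho)=2j$, comparison with Theorem \ref{thm:control} proves the claim.

Now let $\lambda$ be any faithful weight. Since $V_{\lambda+\mu}$ is a direct summand of $V_\lambda\otimes V_\mu$, Theorem \ref{thm:borel} embeds $\cS_{\lambda+\mu}$ in $H^*_!(Y_K,V_\lambda\otimes V_\mu)$. The result follows from Theorem \ref{thm:control}, whose constant does not depend on $T$.
\end{proof}

\begin{remark}
Corollary \ref{cor:littleo} is applied to one operator at a time and only in very regular weights, so no rate or uniformity is needed there. The constant $C$ comes entirely from Theorem \ref{thm:rank}, and we have not made it explicit.
\end{remark}

\subsection{Prescribed local components}

For an irreducible smooth representation $\sigma$ of $G(\QQ_\ell)$, let $\cS_\lambda[\sigma]$ be the part of $\cS_\lambda$ coming from those $\pi$ with $\pi_\ell\cong\sigma$.

\begin{theorem}[Theorem C]\label{thm:local}
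Fix $K$, $\ell$ and $\mu$. There is a constant $C$ such that $\dim\cS_{\lambda+\mu}[\sigma]\le C\,e(\lambda)$ for all faithful $\lambda$ and all $\sigma$ that are not square-integrable.
\end{theorem}

\begin{proof}
After shrinking $K$ we may assume $K=K^\ell K_\ell$. Let $\cW$ be as in Lemma \ref{lem:local}. Then $\cS_{\lambda+\mu}[\sigma]$ lies in the kernel of a non-degenerate element of $\cW$, so Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}
The condition on $\sigma$ cannot be dropped. For $G=\PGL_2$ and level $\Gamma_0(\ell)$, a positive proportion of the forms are Steinberg at $\ell$.
\end{remark}

\subsection{Siegel and Hilbert modular forms}

We use the notation $S_k$ and $d=g(g+1)/2$ of the introduction. The operator $T_i(\ell^2)$ is the double coset of $\operatorname{diag}(1_{g-i},\ell1_i,\ell^21_{g-i},\ell1_i)$.

\begin{theorem}[Theorem A]\label{thm:siegel}
Let $\Sigma$ be a finite set of primes not dividing $N$, and let $n\ge1$. There is a constant $C$ such that $\dim\ker(Q\mid S_k)\le Ck^{d-1}$ for all $k\ge1$ and all non-zero polynomials $Q$ of degree at most $n$ in the operators $T(\ell)$ and $T_i(\ell^2)$, for $\ell\in\Sigma$ and $1\le i<g$.
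\end{theorem}

\begin{proof}
Take $G=\PGSp_{2g}$, and let $K$ be the level corresponding to $\Gamma_0(N)$. Let $(a_1,\dots,a_g)$ be the highest weight of $\xi$. We may assume that $k$ is large. We may also assume that $\sum_i(a_i+k)$ is even, since otherwise $S_k=0$. Then
\[ \lambda_k=(a_1+k-g-1,\dots,a_g+k-g-1) \]
is a dominant weight of $G$. The adelic lifts of the forms in $S_k$ generate cuspidal representations whose archimedean component is the holomorphic discrete series with the infinitesimal character of $V_{\lambda_k}$; see \cite{AS01}. This representation has non-zero cohomology with coefficients in $V_{\lambda_k}$, so $S_k$ embeds in $\cS_{\lambda_k}$.

Under this embedding, each standard Hecke operator corresponds to a non-zero multiple of a fixed double coset, the multiple depending on $k$. These $g|\Sigma|$ double cosets are algebraically independent in $\bigotimes_{\ell\in\Sigma}\cH(K_\ell)$. Hence $Q$ acts as a non-zero element of the fixed space $\cW$ of polynomials of degree at most $n$ in them. This element is non-degenerate by Lemma \ref{lem:spherical}.

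Finally, write $\lambda_k=\lambda+\mu$, where $\lambda=(2j,\dots,2j)$ and $\mu$ is one of at most two fixed dominant weights of $G$. Then $m(\lambda)=2j=k+O(1)$. By Weyl's dimension formula, $\dim V_\lambda$ is a polynomial in $j$ of degree $d$. So $e(\lambda)=O(k^{d-1})$, and Theorem \ref{thm:main} gives the result.
\end{proof}

For example, having a non-regular Satake parameter at $\ell$ is a non-trivial polynomial condition. So at most $O(k^{d-1})$ members of an eigenbasis of $S_k$ have this property.

\begin{corollary}\label{cor:hilbert}
Let $F$ be a totally real field of degree $r$, let $\fn$ be a non-zero ideal of its ring of integers, and let $n\ge1$. Let $\Sigma$ be a finite set of rational primes, unramified in $F$ and prime to $\fn$. There is a constant $C$ with the following property. For every non-zero polynomial $Q$ of degree at most $n$ in the operators $T_\fl$ with $\fl$ above $\Sigma$, and all even $k_1,\dots,k_r\ge4$, the kernel of $Q$ on the Hilbert cusp forms of weight $(k_1,\dots,k_r)$, level $\fn$ and trivial central character has dimension at most $Ck_1\cdots k_r/\min_ik_i$.
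\end{corollary}

\begin{proof}
These forms embed in $\cS_\lambda$ for $G=\Res_{F/\QQ}\PGL_2$ and the weight $\lambda$ with coordinates $k_i-2$. Apply Lemma \ref{lem:spherical} and Theorem \ref{thm:main} with $\mu=0$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $F$ be real quadratic, and let $\ell=\fl\fl'$ be a split prime. The base changes of the eigenforms in $S_k(\SL_2(\ZZ))$ are linearly independent cusp forms of weight $(k,k)$ annihilated by $T_\fl-T_{\fl'}$. There are $k/12+O(1)$ of them, while our upper bound is $O(k)$. So the exponent in Theorem \ref{thm:main} cannot be improved in general. We do not claim that it is optimal for a single eigenvalue of $T(\ell)$ on Siegel forms.
\end{remark}

\section{Proof of the corank estimate}\label{sect:corank}

It remains to prove Theorem \ref{thm:corank}. We use the notation of \S\ref{sect:setup}. Let $\cO$ be the ring of integers of $\Qpbar$, with maximal ideal $\fm$. There are only finitely many possible supports for $\lambda$. We may therefore fix a set $I$ of simple roots meeting every simple factor, and consider only weights with support $I$.

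\subsection{Polynomial models}

Let $P\subset\cG$ be the parabolic subgroup that contains the negative Borel subgroup and whose Levi factor has the complement of $I$ as its set of simple roots. Let $U$ be the unipotent radical of the opposite parabolic. Multiplication $P\times U\to\cG$ is an open immersion. The root subgroups give an isomorphism of $\Zp$-schemes $z\mapsto u(z)$ from affine $D$-space to $U$, where $D=\dim U$.

A dominant weight $\lambda$ with support contained in $I$ extends to a character of $P$. By the Borel--Weil theorem, $V_\lambda$ is the space of regular functions $\phi$ on $\cG_{\Qpbar}$ satisfying $\phi(xg)=\lambda(x)\phi(g)$ for $x\in P$, with the action by right translation. Restriction to $U$ identifies $V_\lambda$ with a subspace of $\Qpbar[z]=\Qpbar[z_1,\dots,z_D]$. The highest weight vector becomes the constant $1$, and $V_\lambda\cdot V_{\lambda'}\subset V_{\lambda+\lambda'}$.

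Fix a dominant weight $\nu$ with support exactly $I$. The highest weight vector of $V_\nu$ is a section of a line bundle on $P\backslash\cG$ whose non-vanishing locus is the open cell $U$. Hence
\begin{equation}\label{eq:exhaust}
V_\nu\subset V_{2\nu}\subset\cdots\qquad\text{and}\qquad\bigcup_{c\ge1}V_{c\nu}=\Qpbar[z].
\end{equation}

Let $R=\Zp\langle z\rangle$ be the $p$-adic completion of $\Zp[z]$, and write $\|\cdot\|$ for the Gauss norm. For $h\in K_p$, the point $u(z)h\in\cG(R)$ is congruent to $u(z)$ modulo $p^3$, so it lies in the open cell. Thus $u(z)h=x(z,h)\,u(z\cdot h)$ for unique $x(z,h)\in P(R)$ and $z\cdot h\in R^D$, which depend continuously on $h$. Setting $j_\lambda(z,h)=\lambda(x(z,h))$, we obtain
\begin{equation}\label{eq:action}
(h\phi)(z)=j_\lambda(z,h)\,\phi(z\cdot h),\qquad j_\lambda(z,h)\equiv1,\quad z\cdot h\equiv z\pmod{p^3}.
\end{equation}
These congruences hold for every $\lambda$. We can substitute for $z$ any point with coordinates in a $p$-adically complete $\Zp$-algebra.

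\subsection{Measures modulo \texorpdfstring{$p$}{p}}

We view elements of Iwasawa algebras as measures, and use multi-index notation; in particular $\binom{z}{a}=\prod_i\binom{z_i}{a_i}$. The next lemma plays the role of the faithfulness theorems of Ardakov--Wadsley \cite{AW14} and Fu \cite[Theorem 1.5]{Fu24}. We prove it by a Kronecker substitution.

\begin{lemma}\label{lem:faithful}
For every non-zero $f\in\FF_p[[K_p]]$ there exist $y\in\Zp^D$ and $a\in\NN^D$ such that
\[ \int_{K_p}\binom{y\cdot h}{a}\,df(h)\ne0. \]
\end{lemma}

\begin{proof}
Choose $\theta_1,\dots,\theta_D\in\Zp$ linearly independent over $\QQ$, and put
\[ y(t)=\big((1+t)^{\theta_1},\dots,(1+t)^{\theta_D}\big)\in\Zp[[t]]^D. \]
The series $(1+t)^\theta$ for distinct $\theta$ are linearly independent. So the coordinates of $y(t)$ are algebraically independent over $\Qpbar$, and the formal arc $y(t)$ is Zariski dense in the flag variety $(P\backslash\cG)_{\Qpbar}$.

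The stabilizers in $\cG(\Qpbar)$ of the jets $y(t)\bmod t^r$ form a decreasing sequence of Zariski closed subgroups. An element of their intersection fixes the arc, and hence the whole flag variety. It is therefore trivial, since $\cG$ is adjoint and $P$ contains no simple factor. By Noetherianity, the stabilizer is already trivial for some $r$. Write
\[ (y(t)\cdot h)_i=\sum_{s\ge0}y_{i,s}(h)\,t^s,\qquad y_{i,s}(h)\in\Zp. \]
Then $h\mapsto(y_{i,s}(h))_{1\le i\le D,\ 0\le s<r}$ is a continuous injection $K_p\to\Zp^{Dr}$. The pushforward of $f$ along it is non-zero, and so is its Amice transform
\[ \Phi(X)=\int\prod_{i}\prod_{s<r}(1+X_{i,s})^{y_{i,s}(h)}\,df(h)\in\FF_p[[X]]. \]

Order the exponents lexicographically, listing the variables with larger $s$ first. Let $b=(b_{i,s})$ be the least exponent occurring in $\Phi$. Choose a power $q>1$ of $p$ exceeding every $b_{i,s}$, and set
\[ y=y(q),\qquad a_i=\sum_{s<r}b_{i,s}q^s<q^r. \]
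We have $(y\cdot h)_i=\sum_sy_{i,s}(h)q^s$, and $(1+Z)^{q^s}=1+Z^{q^s}$ in characteristic $p$. Therefore
\[ \int\prod_i(1+Z_i)^{(y\cdot h)_i}\,df(h)\equiv\Phi\big((Z_i^{q^s})_{i,s}\big)\pmod{Z_1^{q^r},\dots,Z_D^{q^r}}. \]
The coefficient of $Z^a$ on the left is the integral in the statement. On the right, it is the sum of the coefficients of $X^{b'}$ in $\Phi$, over all $b'$ with $\sum_sb'_{i,s}q^s=a_i$ for every $i$.

Suppose that such a $b'$ differs from $b$, and let $s$ be the largest second index at which they differ. Since $\sum_{s'<s}b_{i,s'}q^{s'}<q^s$, we have $b'_{i,s}\le b_{i,s}$ for every $i$. Thus $b'$ precedes $b$, and does not occur in $\Phi$. The sum therefore reduces to the coefficient of $X^b$, which is non-zero.
\end{proof}

\subsection{Differential operators of infinite order}

The following is a uniqueness statement for a $p$-adic Cauchy problem, in the spirit of Weierstrass division.

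\begin{lemma}\label{lem:cauchy}
Let $E\subset\Qpbar$ be a finite extension of $\Qp$, and let $b\ge0$. Suppose that $\alpha_j\in E\langle z\rangle$, for $j\in\NN^D$, satisfy
\[ \|\alpha_j\|\le|p|^{3|j|}\quad\text{for all }j,\qquad\max_j\|\alpha_j\|\ge|p|^b. \]
Then there is a non-zero polynomial $\psi\in\Qpbar[z]$ of degree at most $b$ such that the operator $A=\sum_j\alpha_j\,\partial^j/j!$ is injective on $\psi\,\Qpbar[z]$.
\end{lemma}

\begin{proof}
Write $A=\sum_j\beta_j\,(p\partial)^j$, where $\beta_j=\alpha_j/(p^{|j|}j!)$. Since $|j!|\ge|p|^{|j|}$, we have $\|\alpha_j\|\le\|\beta_j\|\le|p|^{|j|}$. Let $J$ be the set of $j$ for which $\|\beta_j\|$ is maximal. The maximum is at least $|p|^b$, so $|j|\le b$ for all $j\in J$.

Rescale $A$ so that this maximum is $1$. For $j\in J$ the reduction of $\beta_j$ is a non-zero polynomial. As $\cO/\fm$ is infinite, there is a point $z_0\in\cO^D$ such that $\beta_j(z_0)$ is a unit for every $j\in J$. Put
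\[ w=z-z_0,\qquad\varepsilon_i=\frac{w^i}{p^{|i|}\,i!}\quad(i\in\NN^D). \]
Let $\cL\subset\Qpbar[[w]]$ be the module of all formal sums $\sum_ix_i\varepsilon_i$ with $x_i\in\cO$. Writing $1_l$ for the $l$-th unit vector, we have
\[ (p\partial)^j\varepsilon_i=\varepsilon_{i-j},\qquad w_l\,\varepsilon_i=p\,(i_l+1)\,\varepsilon_{i+1_l}, \]
where $\varepsilon_{i-j}=0$ if $i-j\notin\NN^D$. By the second formula, multiplication by $\beta_j\in\cO[[w]]$ preserves $\cL$, and agrees modulo $p\cL$ with multiplication by $\beta_j(z_0)$. So for a polynomial $\phi=\sum_ix_i\varepsilon_i$ in $\cL$, the coefficient of $\varepsilon_i$ in $A\phi$ is congruent to
\begin{equation}\label{eq:symbol}
\sum_{j\in J}\beta_j(z_0)\,x_{i+j}\pmod{\fm}.
\end{equation}

Let $a$ be the lexicographically largest element of $J$, and take $\psi=w^a$. Let $\phi\ne0$ be a polynomial divisible by $\psi$, scaled so that $\max_i|x_i|=1$. Let $i_0$ be the lexicographically smallest index for which $x_{i_0}$ is a unit. Then $i=i_0-a$ lies in $\NN^D$. For $j\in J$ other than $a$, the index $i+j$ precedes $i_0$, so $x_{i+j}\in\fm$. Hence \eqref{eq:symbol} is congruent to the unit $\beta_a(z_0)x_{i_0}$, and $A\phi\ne0$.
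\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:corank}]
The intersection $W_0=W\cap\Lambda$ is a $\Zp$-lattice in $W$, and $W_0/pW_0$ embeds in $\FF_p[[K_p]]$. By Lemma \ref{lem:faithful} and finite-dimensionality, there is a finite set of pairs $(y,a)$ such that the linear forms
\[ f\longmapsto\int\binom{y\cdot h}{a}\,df(h) \]
have trivial common kernel on $W_0/pW_0$. They then have trivial common kernel on $W_0\otimes\cO/\fm$ as well. Choose an integer $b\ge0$ such that $p^b\binom za\in\Zp[z]$ for each of these pairs. By \eqref{eq:exhaust}, there is an integer $c$ such that $V_{c\nu}$ contains all polynomials of degree at most $b$. Both $b$ and $c$ depend only on $W$ and $I$.

Let $f\in\overline W$ be non-zero, and let $\lambda$ have support $I$. After scaling, we may assume that $f$ lies in $W_0\otimes\cO$ and is non-zero modulo $\fm$. Define an operator on polynomials by
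\[ (A\phi)(z)=\int j_\lambda(z,h)\,\phi(z\cdot h)\,df(h). \]
By \eqref{eq:action}, its restriction to $V_\lambda$ is the action of $f$. Taylor's formula gives
\[ A=\sum_j\alpha_j\,\frac{\partial^j}{j!},\qquad\alpha_j=\int j_\lambda(z,h)\,(z\cdot h-z)^j\,df(h), \]
and $\|\alpha_j\|\le|p|^{3|j|}$ by \eqref{eq:action}.

For one of our pairs $(y,a)$, the integral $\int\binom{y\cdot h}{a}\,df(h)$ is a unit. Put $\phi=\binom za$. Since $j_\lambda\equiv1\bmod p$ and $\phi$ takes integral values on $\Zp^D$, the value $(A\phi)(y)$ is a unit too. The operators $\partial^j/j!$ do not increase the Gauss norm, so
\[ 1\le\|A\phi\|\le\max_j\|\alpha_j\|\cdot\|\phi\|\le|p|^{-b}\max_j\|\alpha_j\|. \]
Lemma \ref{lem:cauchy} now provides a non-zero $\psi\in V_{c\nu}$ such that $A$ is injective on $\psi\,\Qpbar[z]$.

If $\lambda-c\nu$ is not dominant, then $m(\lambda)$ is bounded in terms of $c\nu$, and the trivial estimate suffices. Otherwise $\psi V_{\lambda-c\nu}$ is a subspace of $V_\lambda$ on which $f$ is injective. Weyl's dimension formula then gives
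\[ \frac{\dim\ker(f\mid V_\lambda)}{\dim V_\lambda}\le1-\prod_{\gamma>0}\left(1-\frac{c\,\langle\nu,\gamma^\vee\rangle}{\langle\lambda+\rho,\gamma^\vee\rangle}\right)\le\sum_{\gamma>0}\frac{c\,\langle\nu,\gamma^\vee\rangle}{\langle\lambda+\rho,\gamma^\vee\rangle}, \]
where $\gamma$ runs over the positive roots. If $\langle\nu,\gamma^\vee\rangle\ne0$, then $\gamma^\vee$ involves the coroot of some element of $I$, and so $\langle\lambda+\rho,\gamma^\vee\rangle\ge m(\lambda)$. The last sum is therefore at most $C/m(\lambda)$, with $C=c\sum_{\gamma>0}\langle\nu,\gamma^\vee\rangle$ independent of $f$ and $\lambda$.
\end{proof}

\end{document}
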